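\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=16cm,hmarginratio=1:1]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\bw}{\mathbf w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\oA}{\overline{\mathcal A}}
\newcommand{\oU}{\overline{\mathcal U}}
\newcommand{\hA}{\widehat{\mathcal A}}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\tC}{\widetilde{\mathscr C}}
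\newcommand{\ex}{\mathrm{ex}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codeg}{codeg}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Monoidal Categorification of Braid Varieties in All Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct monoidal categorifications for the braid varieties of every
finite type, and for the twisted products of flag varieties of every
symmetrizable Kac--Moody type. The Grothendieck ring is the quantum upper
cluster algebra in which no frozen variable is inverted. As the main step,
we prove that the quantum cluster monomials of a quantum unipotent
coordinate ring are classes of simple modules over an arbitrary quiver
Hecke algebra, symmetric or not. We also determine the nonlocalized
Grothendieck rings of Bi's Hernandez--Leclerc categories, for every
complete duality datum. An example in type $D_4$ shows that the upper
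cluster algebra cannot be replaced by the cluster algebra. It disproves a
conjecture of Kashiwara, Kim, Oh, and Park.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C=(c_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix,
and let $G$ be the simply connected Kac--Moody group of $C$, with opposite
Borel subgroups $B^\pm$. A positive braid word $\beta=(i_1,\ldots,i_r)$
defines a space of chains of flags
\[
 B^+=F_0\xrightarrow{s_{i_1}}F_1\xrightarrow{s_{i_2}}\cdots
 \xrightarrow{s_{i_r}}F_r .
\]
For a Weyl group element $v$ below the Demazure product $\delta(\beta)$,
the \emph{twisted product} $Z(v,\beta)$ is the locus where
$F_r\in B^-vB^+/B^+$. It is an open Richardson variety when $\beta$ is
reduced. When $C$ has finite type and $v=\delta(\beta)$, it is the
\emph{braid variety} $X(\beta)$. Coordinate rings of braid varieties are
cluster algebras \cite{CGGLSS,GLSB}, and those of twisted products are
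upper cluster algebras \cite{BY}.

Following Hernandez and Leclerc \cite{HL}, one seeks a monoidal category
whose Grothendieck ring is such an algebra and in which cluster monomials
are classes of simple objects. Four algebras must be distinguished. We
write $\oA_q\subseteq\oU_q$ for the quantum cluster algebra and the quantum
upper cluster algebra with noninvertible frozen variables, and
$\cA_q\subseteq\cU_q$ for their localizations at the frozen variables.

Kang, Kashiwara, Kim, and Oh \cite{KKKO} categorified the quantum unipotent
coordinate ring $A_q(\mathfrak n(w))$ by a category $\sC_w$ of modules over
a symmetric quiver Hecke algebra. Seeds of arbitrary braid words were
categorified in \cite{Qin24,KKOP25} in type $ADE$, and in \cite{Bi4} for
symmetric $C$. For braid varieties, Qin \cite{Qin24} proved $\cA_q=\cU_q$,
constructed common triangular bases, and gave a quasi-categorification in
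symmetric type. Bi \cite{Bi3}, continuing \cite{Bi1}, then proved that the
quantum Grothendieck ring of a subcategory $\sD_\DD(\beta)$ of a
Hernandez--Leclerc category becomes $\cA_q$ after localization. That theorem
assumes type $ADE$ and a duality datum $\DD$ coming from a $Q$-datum.

The nonlocalized problem has been studied for open Richardson varieties of
symmetric type. After \cite{Bi2}, Kashiwara, Kim, Oh, and Park
\cite{KKOP26} proved that their category $\sC_{w,v}$ satisfies
\begin{equation}\label{eq:sandwich}
 \oA_q\subseteq K(\sC_{w,v})\subseteq\oU_q,
\end{equation}
and they conjectured that $\oA_q=\oU_q$.

Less is known when $C$ is not symmetric. Cluster monomials belong to the
dual canonical basis \cite{Qin20,McN}, but that basis need not consist of
classes of simple modules. The argument of \cite{KKKO} uses affinizations,
which are not known to exist for the modules concerned. The initial
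clusters are treated in \cite{KKOP24}. Folding homomorphisms are
constructed in \cite{JO}, where a categorical realization is left as a
problem.

In this paper we remove the restriction on the type and the localization,
and we decide which nonlocalized algebra is categorified.

\subsection{Main results}

\subsubsection{Braid varieties in all types}
Put $\Bbbk=\ZZ[q^{\pm1/2}]$. Classes of objects are compared with cluster
monomials up to powers of $q^{1/2}$.

\begin{theorem}[Theorem~\ref{thm:main}]\label{intro:main}
Let $\bt$ be the quantum seed of a braid variety of any finite type, or of a
twisted product of any symmetrizable type. Over any field there is a graded
abelian monoidal category $\sD(\bt)$ with the following properties.
\begin{enumerate}
\item One has $K(\sD(\bt))\cong\oU_q(\bt)$.
\item Every quantum cluster monomial is the class of a real simple object,
and every exchange relation comes from a nonsplit short exact sequence.
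\item In every seed, the class of a simple object is pointed and copointed,
and its Laurent coefficients lie in $\NN[q^{\pm1/2}]$.
\item The localized simple classes form a $\Bbbk$-basis of $\cU_q(\bt)$, and
they specialize to a basis of the coordinate ring of the variety. For a
braid variety, the localized Grothendieck ring is $\cA_q(\bt)$.
\end{enumerate}
\end{theorem}

In particular, quantum Laurent positivity holds for these
skew-symmetrizable seeds. The theorem rests on the following extension of
\cite{KKKO}.

\begin{theorem}[Theorem~\ref{thm:KLR}]\label{intro:KLR}
For every quiver Hecke algebra, of any symmetrizable type and over any
field, and for every $w$, the category $\sC_w$ is a monoidal
categorification of $A_q(\mathfrak n(w))$.
\end{theorem}

\subsubsection{Nonlocalized Grothendieck rings}
The categories already in the literature admit the same description.

\begin{theorem}[Theorems~\ref{thm:HL} and~\ref{thm:Cwv}]
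In type $ADE$, the quantum Grothendieck ring of Bi's category
$\sD_\DD(\beta)$ is $\oU_q$. For every quantum affine algebra and every
complete duality datum $\DD$, the category $\sD_\DD(\beta)$ categorifies the
classical algebra $\oU$. The second inclusion in \eqref{eq:sandwich} is an
equality.
\end{theorem}

The strongest statement one could hope for has $\oA_q$ in place of $\oU_q$.
It is false.

\begin{theorem}[Theorem~\ref{thm:example}]
In type $D_4$ there is a seed with $\oA_q\neq\oU_q$ that belongs both to a
braid variety and to an open Richardson variety. Thus the conjecture of
\cite{KKOP26} fails, and neither $K(\sC_{w,v})$ nor the Grothendieck ring of
$\sD_\DD(\beta)$ is generated by cluster variables in general.
\end{theorem}

We do not address the equality $\cA_q=\cU_q$ for infinite Weyl groups. Nor
do we claim that the basis in Theorem~\ref{intro:main} is the common
triangular basis, or that the cluster-variable modules have affinizations.

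The proof has two stages. Section~\ref{sec:rigid} gives a criterion for
monoidal categorification that involves no $R$-matrices. If the monomials of
one cluster are simple, then rigidity forces every simple class to be
pointed and copointed in that cluster. This in turn forces the monomials of
the adjacent clusters to be simple. Section~\ref{sec:KLR} applies the
criterion to the rigid localization of $\sC_w$ from \cite{KKOP21,KKOP23}.
In the second stage, Section~\ref{sec:braid} passes from reduced words to
arbitrary words and then to subseeds. Section~\ref{sec:example} contains the
example.

Several ideas are borrowed. Propagating a basis along mutations by means of
degrees, codegrees, and a twist automorphism is Qin's method
\cite{Qin17,Qin20}. Here rigidity and positivity replace his
Kazhdan--Lusztig triangularity. Pointedness of simple classes in symmetric
type is due to Kashiwara and Kim \cite{KK}, and rigidity was used for
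categorification, together with $R$-matrices, by Cautis and Williams
\cite{CW}. Enlarging the Cartan matrix to make a word reduced goes back to
\cite{BH,Qin24}. Proposition~\ref{prop:word} for symmetric $C$ should be
compared with \cite{Bi4}, and Proposition~\ref{prop:subseed} is a
nonlocalized relative of the freezing theorem in \cite[Section~5]{Qin24}.

\section{Cluster algebras}\label{sec:cluster}

\subsection{Quantum cluster algebras}
A \emph{quantum seed} $\bt$ has a finite vertex set $V$, a subset $V_\ex$
of exchangeable vertices, and columns $b_k=(b_{jk})_j\in\ZZ^V$ for
$k\in V_\ex$. It also has an integral skew-symmetric form $\Lambda$ on
$\ZZ^V$ such that $\Lambda(b_k,e_j)=0$ for $j\neq k$ and
$\Lambda(b_k,e_k)>0$. Hence the columns are linearly independent and
$b_{kk}=0$. The quantum torus $\cT_q(\bt)$ has a $\Bbbk$-basis
$(x^g)_{g\in\ZZ^V}$ with $x^gx^h=q^{\Lambda(g,h)/2}x^{g+h}$, and
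$x_j=x^{e_j}$. The \emph{support} of an element is the set of its exponents.
The mutation $\mu_k$ of \cite{BZ} replaces $x_k$ by
\[
 x_k'=x^{-e_k+[b_k]_+}+x^{-e_k+[-b_k]_+}.
\]

A \emph{cluster monomial} is an element $x^g$, $g\in\NN^V$, of a seed
mutation equivalent to $\bt$. A \emph{localized} cluster monomial may have
negative frozen exponents. These two kinds of monomials generate
$\oA_q(\bt)$ and $\cA_q(\bt)$, respectively. The algebra $\cU_q(\bt)$ is the
intersection of the tori of all seeds in the mutation class. Its subalgebra
$\oU_q(\bt)$ consists of the elements whose frozen exponents are nonnegative
in every seed. We omit the subscript $q$ for the classical algebras over
$\ZZ$. Lemmas~\ref{lem:Laurent}, \ref{lem:maximal}, and~\ref{lem:subseed}
also hold classically, with the same proofs.

\begin{lemma}\label{lem:Laurent}
Let $f\in\cT_q(\bt)$.
\begin{enumerate}
\item One has $f\in\cU_q(\bt)$ if and only if, for all $k\in V_\ex$ and
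$m>0$, the part of $f$ with $x_k$-exponent $-m$ equals $(x_k')^mp$ for some
$p\in\cT_q(\bt)$ not involving $x_k$.
\item An element of $\cU_q(\bt)$ lies in $\oU_q(\bt)$ as soon as its frozen
exponents in $\bt$ are nonnegative.
\item Let $f\in\cU_q(\bt)$, $k\in V_\ex$, and $h\in\supp f$ with
$h_k=-m<0$. The part of $f$ supported on $h+\ZZ b_k$ has two exponents that
differ by $nb_k$ with $n\geq m$. If no two differ by more than $mb_k$, this
part is a $\Bbbk$-multiple of some $(x_k')^mx^a$ with $a_k=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the upper bound theorem together with its rank-one case; see
\cite[Section~5]{BZ} and \cite{BFZ}. Passing to $\mu_k\bt$ multiplies or
divides each $x_k$-homogeneous part of $f$ by exchange binomials, and these
are not divisible by a frozen variable. So the least exponent of each frozen
variable is unchanged, which gives (2). The element $(x_k')^m$ is supported
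on a segment $\{g+jb_k\mid0\leq j\leq m\}$ and has invertible end
coefficients. Decomposing $p$ along the cosets of $\ZZ b_k$ gives (3).
\end{proof}

\subsection{Degrees and twists}
Write $h\preceq g$ if $h\in g+\sum_k\NN b_k$. An element is \emph{pointed}
at its \emph{degree} $g$ if $g$ is the greatest element of its support and
the coefficient of $x^g$ is a power of $q^{1/2}$. Using the least element
instead defines \emph{copointed} elements and \emph{codegrees}. Products of
pointed elements are pointed, and degrees add.

Classical cluster variables are pointed in every seed. If one has degree $g$
in $\bt$, its degree $g'$ in $\mu_k\bt$ is given by
\begin{equation}\label{eq:tropical}
 g_k'=-g_k,\qquad
 g_j'=g_j+[b_{jk}]_+[g_k]_+-[-b_{jk}]_+[-g_k]_+\quad(j\neq k);
\end{equation}
see \cite{FZ,GHKK}. The same holds after multiplication by a frozen Laurent
monomial.

\begin{lemma}\label{lem:maximal}
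Let $f=\sum_ic_if_i$ be a finite sum with all $c_i\neq0$, where the $f_i$
are pointed at distinct degrees. The maximal elements of $\supp f$ are
exactly the maximal elements among the $\deg f_i$. The analogous statement
holds for codegrees and minimal elements.
\end{lemma}

\begin{proof}
A maximal degree $\deg f_i$ lies in the support of no other $f_j$, so it
lies in $\supp f$. Every element of $\supp f$ is below such a degree.
\end{proof}

We call a ring automorphism $\theta$ of $\cU(\bt)$ a \emph{twist at $\bt$}
if it satisfies three conditions:
\begin{itemize}
\item it inverts every frozen variable;
\item $\theta(x_j)$ is pointed at $-e_j$ for every $j$;
\item up to order and frozen Laurent monomials, the $\theta(x_j)$ with
$j\in V_\ex$ are the exchangeable variables of a seed mutation equivalent
to $\bt$.
\end{itemize}
The next lemma is essentially known (compare \cite{Qin17,Qin20}). We prove
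it in the form we need.

\begin{lemma}\label{lem:twist}
A twist $\theta$ at $\bt$ is a twist at every seed of the mutation class.
In each such seed, $\theta^{-1}(x_j)$ is copointed at $-e_j$ for every $j$.
\end{lemma}

\begin{proof}
Fix $k\in V_\ex$. Let $\bs$ be the seed in the third condition, with
variables $z_j$ labeled to match the $x_j$. Then $\theta(x^g)=z^{\psi g}$,
where $\psi$ is a lattice automorphism preserving the exchangeable
coordinates. The element $\theta(x_k')\in\cU(\bt)$ is a sum of two monomials
with $z_k$-exponent $-1$. By Lemma~\ref{lem:Laurent}(3), $\psi b_k$ is an
integer multiple of $b_k(\bs)$. The same argument for $\theta^{-1}$ shows
that the multiple is $\pm1$. Hence $\theta(x_k')=z_k'z^h$ with $h_k=0$. For
exchangeable $j\neq k$, the least exponent of $x_j$ in $x_k'$ is zero, and
so is that of $z_j$ in $z_k'$. Thus $z^h$ is frozen, and the third condition
holds at $\mu_k\bt$.

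Now compute degrees in $\mu_k\bt$. By \eqref{eq:tropical}, $\theta(x_j)$
has degree $-e_j$ for $j\neq k$, and $\theta(x_k)$ has degree
$e_k-[-b_k]_+$. The $k$-th column of $\mu_k\bt$ is $-b_k$, so
\[
 \theta(x_k')\theta(x_k)=\theta(x^{[b_k]_+})+\theta(x^{[-b_k]_+})
\]
is pointed at $-[-b_k]_+$. Therefore $\theta(x_k')$ has degree $-e_k$, and
$\theta$ is a twist at $\mu_k\bt$.

Finally, write $\theta^{-1}(x_j)=\sum_hc_hx^h$ in any seed. For $a$ with
large entries we have $x_j\theta(x^a)=\sum_hc_h\theta(x^{a+h})$. The left
side is pointed at $e_j-a$, and $\theta(x^{a+h})$ is pointed at $-a-h$. By
Lemma~\ref{lem:maximal}, $c_{-e_j}=1$, and $h\succeq-e_j$ whenever
$c_h\neq0$.
\end{proof}

\subsection{Word seeds}
Let $(\alpha_i,\alpha_j)=d_ic_{ij}$ be the invariant form, with
$d_i\in\ZZ_{>0}$. For a word $\beta=(i_1,\ldots,i_r)$, let $k^+$ and $k^-$
be the next and the previous position of color $i_k$, or $\pm\infty$ if
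there is none. The \emph{word seed} $\bs(\beta)$ has vertices $1,\ldots,r$,
and $k$ is exchangeable when $k^+<\infty$. Its columns are
\begin{equation}\label{eq:B}
 b_{pk}=\begin{cases}
 1,&p=k^-,\\ -1,&p=k^+,\\
 c_{i_pi_k},&p<k<p^+<k^+,\\
 -c_{i_pi_k},&k<p<k^+<p^+,\\
 0,&\text{otherwise}.\end{cases}
\end{equation}
Put $u_k=e_k-e_{k^-}$, with $e_{-\infty}=0$, and
$\alpha_k^\beta=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. The $u_k$ form a
basis of $\ZZ^r$. The form $\Lambda$ and a linear weight map are defined by
\begin{equation}\label{eq:Lambda}
 \Lambda(u_k,u_l)=-(\alpha_k^\beta,\alpha_l^\beta)\quad(k<l),\qquad
 \wt u_k=\alpha_k^\beta .
\end{equation}
This is a quantum seed; see \cite{JO}. In type $ADE$ it is the seed of
\cite{Bi3}, after negating both matrices and putting $t=q^{-1}$. By
\cite[Theorem~8.10]{Qin24}, the ordered monomials in $r$ distinguished
cluster variables form a basis of the nonlocalized upper cluster algebra,
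both in the quantum and in the classical case. Hence
\begin{equation}\label{eq:wordAU}
 \oA_q(\bs(\beta))=\oU_q(\bs(\beta)),\qquad
 \oU_q(\bs(\beta))/(q^{1/2}-1)=\oU(\bs(\beta)).
\end{equation}

\subsection{Subseeds and the seeds of braid varieties}\label{sec:subseeds}
Let $J\subseteq V$ and $J_\ex\subseteq J\cap V_\ex$, and suppose that
$b_k\in\ZZ^J$ for all $k\in J_\ex$. Restricting the variables, the columns,
and $\Lambda$ gives a quantum seed $\bt'$, called a \emph{subseed} of $\bt$.
Mutation at $J_\ex$ preserves the condition and commutes with restriction.
So cluster monomials of $\bt'$ are cluster monomials of $\bt$. The subseed
is \emph{saturated} if $J_\ex=\{k\in J\cap V_\ex\mid b_k\in\ZZ^J\}$. We put
$\Gamma=\sum_{k\in J_\ex}\ZZ b_k\subseteq\ZZ^J$.

\begin{lemma}\label{lem:subseed}
\leavevmode
\begin{enumerate}
\item The algebra $\oU_q(\bt')$ lies in $\oU_q(\bt)$. It is spanned by
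elements supported on a single coset of $\Gamma$ in $\ZZ^J$.
\item Every element of $\oU_q(\bt)$ supported on such a coset lies in
$\oU_q(\bt')$.
\item If $\bt'$ is saturated, then $\oU_q(\bt')=\oU_q(\bt)\cap\cT_q(\bt')$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $f\in\cT_q(\bt')$ lies in $\oU_q(\bt')$ exactly when it satisfies
the divisibility condition of Lemma~\ref{lem:Laurent}(1) at $J_\ex$ and has
no negative exponent at $J\setminus J_\ex$. For $k\in J_\ex$, the variable
$x_k'$ is the same for both seeds and is supported on one coset of $\Gamma$
in $\ZZ^J$. Thus the condition at $k$ is the same for both seeds, and it
passes to the parts of $f$ on the cosets of $\Gamma$. For
$f\in\oU_q(\bt')$, the condition at the other vertices of $V_\ex$ is
vacuous. This proves (1).

For (2) and (3), it remains to exclude a negative exponent at a vertex
$k\in(J\cap V_\ex)\setminus J_\ex$. By Lemma~\ref{lem:Laurent}(3), this would
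give two exponents differing by a nonzero multiple of $b_k$. In (2) that
contradicts the independence of the columns. In (3) it contradicts
$b_k\notin\ZZ^J$.
\end{proof}

We use two families of subseeds, each quantized by restriction from a word
seed.

\emph{Twisted products.} Denote the $a$-th occurrence of $i$ in $\beta$ by
$(i,a)$, and let $n_i$ be the number of occurrences. Run through the
positions $p$ of the leftmost reduced subexpression for $v$, from left to
right. Let $i=i_p$, and let $a$ and $b$ count the used and the unused
positions of color $i$ in $[1,p]$. Mutate successively at
$(i,b+1),\ldots,(i,n_i-a)$, and mark $(i,n_i-a+1)$. At the end, let
$\bs(v,\beta)$ be the saturated subseed on the unmarked vertices. This is
the algorithm of M\'enard \cite{Me} and Bao--Ye \cite{BY}, and
\cite{BY} proves
\[
 \CC[Z(v,\beta)]\cong\cU(\bs(v,\beta))\otimes\CC .
\]
In type $ADE$, the seed used in \cite[Definition~2.3]{Bi3} is
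$\bs(\delta(\beta),\beta)$.

\emph{Braid varieties.} In every finite type, the seed $\bt$ of $X(\beta)$
from \cite{CGGLSS} arises from a word seed by mutations, freezing, and
deletion of frozen vertices with zero rows \cite[Lemma~7.2]{Qin24}. Thus it
is a subseed of a seed mutation equivalent to a word seed. One has
$\CC[X(\beta)]\cong\cU(\bt)\otimes\CC$ by \cite{CGGLSS}, and
$\cA_q(\bt)=\cU_q(\bt)$ by \cite[Theorem~7.3]{Qin24}.

\section{Rigid monoidal categories}\label{sec:rigid}

\subsection{Pointed categorifications}
A \emph{graded monoidal category} $\sC$ will mean an abelian category whose
objects have finite length, equipped with a biexact tensor product and a
compatible grading shift $q$. We assume that the shift acts freely on the
isomorphism classes of simple objects. Simple objects that differ by a shift
are called \emph{equivalent}. Put
\[
 K(\sC)=\Bbbk\otimes_{\ZZ[q^{\pm1}]}K_0(\sC),\qquad
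 K_1(\sC)=K(\sC)/(q^{1/2}-1),
\]
and write $[M]_1$ for the class of $M$ in $K_1(\sC)$. A \emph{simple class}
is an element $q^{c/2}[L]$ with $L$ simple and $c\in\ZZ$.

If a subalgebra $A\subseteq K(\sC)$ is spanned by simple classes, let
$\sC[A]$ be the full subcategory of objects whose composition factors have
classes in $A$. It is closed under subquotients, extensions, and tensor
products, and $K(\sC[A])=A$.

\begin{definition}\label{def:pointed}
The category $\sC$ is a \emph{pointed categorification} of $\oU_q(\bt)$ if
it is given an isomorphism $K(\sC)\cong\oU_q(\bt)$ that specializes to an
isomorphism $K_1(\sC)\cong\oU(\bt)$, and the following hold in every seed.
\begin{enumerate}
\item[(C1)] Every cluster monomial is a simple class.
\item[(C2)] Simple classes have Laurent coefficients in $\NN[q^{\pm1/2}]$
and are pointed and copointed. Inequivalent simple objects have distinct
degrees and distinct codegrees.
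\item[(C3)] Let $M$ represent a monomial $x^a$ of the seed, and let $N$ be
simple. Both $M\otimes N$ and $N\otimes M$ have a simple head and a simple
socle. For one of these products, the head has degree $a+\deg N$ and the
socle has codegree $a+\codeg N$. For the other, head and socle exchange
roles.
\end{enumerate}
The definition for $\cU_q(\bt)$ is the same, with localized monomials.
\end{definition}

\begin{lemma}\label{lem:consequences}
Let $\sC$ be a pointed categorification of $\oU_q(\bt)$.
\begin{enumerate}
\item The objects representing cluster monomials are real. If $M_k$ and
$M_k'$ represent $x_k$ and $x_k'$, then $M_k\otimes M_k'$ and
$M_k'\otimes M_k$ are nonsplit extensions of the two exchange monomials, in
opposite orders.
\item The tensor product of a frozen object and a simple object is simple.
The simple classes divided by frozen monomials, taken up to powers of
$q^{1/2}$, form a basis of $\cU_q(\bt)$ that specializes to a basis of
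$\cU(\bt)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The square of a cluster monomial is a cluster monomial, which gives reality.
The products in (1) have length two by (C1), and (C3) describes their heads
and socles.

For (2), let $F$ represent a frozen variable $x_j$, and let $L$ be simple.
Let $H$ be the composition factor of $F\otimes L$ of degree $e_j+\deg L$. It
occurs once. By positivity, $f=x_j^{-1}[H]$ has support inside $\supp[L]$,
so $f\in\oU_q(\bt)$. Since $f$ is pointed at $\deg L$,
Lemma~\ref{lem:maximal} shows that $L$ occurs in the expansion of $f$ in
simple classes. By the same lemma, $\codeg L\succeq h$ for some
$h\in\supp f$. As $h\in\supp[L]$, we get $h=\codeg L$. Thus $H$ has codegree
$e_j+\codeg L$. By (C3), $H$ is both the head and the socle of $F\otimes L$,
and so $F\otimes L$ is simple. The same holds for $L\otimes F$.

The localized simple classes span $\cU_q(\bt)$ by
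Lemma~\ref{lem:Laurent}(2), and their specializations span $\cU(\bt)$.
Finitely many of them become distinct simple classes after multiplication by
a frozen monomial. So they are independent, before and after specialization.
\end{proof}

\subsection{A criterion}
If $\sC$ is rigid, its two duality functors are exact and quasi-inverse to
each other. When $K_1(\sC)$ is commutative, they induce mutually inverse
ring automorphisms of it.

\begin{theorem}\label{thm:criterion}
Let $\sC$ be a rigid graded monoidal category with an isomorphism
$K(\sC)\cong\cU_q(\bt_0)$ that specializes to $K_1(\sC)\cong\cU(\bt_0)$.
Suppose that the localized cluster monomials of the seed $\bt_0$ are simple
classes, and that one of the duality functors induces a twist $\theta$ at
$\bt_0$. Then $\sC$ is a pointed categorification of $\cU_q(\bt_0)$.
\end{theorem}

\begin{proof}
Let $\bt$ be a seed whose localized monomials are simple classes. We prove
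that (C2) and (C3) hold in $\bt$, and that the localized monomials of each
$\mu_k\bt$ are simple classes. The theorem then follows by induction.

Let $M^+$ and $M^-$ be the duals of an object $M$, named so that
$[M^\pm]_1=\theta^{\pm1}[M]_1$. If $M$ represents a localized monomial $x^a$
of $\bt$, then Lemma~\ref{lem:twist} gives
\begin{equation}\label{eq:duals}
 [M^+]_1\text{ is pointed at }-a,\qquad
 [M^-]_1\text{ is copointed at }-a.
\end{equation}
Rigidity provides isomorphisms
\begin{equation}\label{eq:adjunction}
\begin{aligned}
 \Hom(M\otimes N,S)&\cong\Hom(N,M^+\otimes S),\\
 \Hom(S,M\otimes N)&\cong\Hom(M^-\otimes S,N),
\end{aligned}
\end{equation}
and their mirror images, in which the tensor products are reversed and $M^+$
and $M^-$ are exchanged. Depending on which dual induces $\theta$, all tensor
products here may have to be reversed. This does not affect the argument.

\smallskip\noindent\emph{Positivity.}
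Let $N$ be an object. Choose $M$ representing $x^a$ so that $x^a[N]$ has no
negative exchangeable exponents. The monomials occurring in $x^a[N]$ are
pairwise inequivalent simple classes. They therefore represent the
composition factors of $M\otimes N$, and their coefficients lie in
$\NN[q^{\pm1/2}]$. So $[N]$ has nonnegative Laurent coefficients, and $[N]$
and $[N]_1$ have the same support. Moreover, $[N']_1\leq[N]_1$
coefficientwise for every subquotient $N'$ of $N$.

\smallskip\noindent\emph{Pointedness.}
Let $N$ be simple, and choose $M$ as above. A simple quotient $S$ of
$M\otimes N$ represents $x^{a+g}$ for some $g\in\supp[N]$. By
\eqref{eq:adjunction}, $N$ embeds in $M^+\otimes S$. The class
$[M^+\otimes S]_1$ is pointed at $g$ by \eqref{eq:duals}. Positivity now
shows that $[N]$ is pointed at $g$.

Let $N'$ be another simple object of degree $g$, and choose one $M$ that
works for both. Up to shifts, $N$ and $N'$ embed in the same object
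$M^+\otimes S$. The coefficient of $x^g$ in its class is $1$, so $N$ and
$N'$ are equivalent.

Taking a simple subobject of $M\otimes N$ and using $M^-$ proves the
statements about codegrees in the same way. Thus (C2) holds in $\bt$.

\smallskip\noindent\emph{Heads and socles.}
Now let $x^a$ be any localized monomial of $\bt$, and let $N$ be simple. If
$S$ is a simple quotient of $M\otimes N$, then $\deg S\preceq a+\deg N$ by
positivity. Since $N$ embeds in $M^+\otimes S$, also
$\deg N\preceq-a+\deg S$. Hence $\deg S=a+\deg N$. Only one composition
factor has this degree, so the head is simple. The other three cases of (C3)
follow in the same way from the other three adjunctions.

\smallskip\noindent\emph{Mutation.}
Up to a power of $q^{1/2}$, a localized monomial of $\mu_k\bt$ has the form
$Z=(x_k')^mx^a$ with $a_k=0$. We may assume $m>0$. In $\bt$, the element $Z$
is supported on a segment
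\[
 \Sigma=\{g+jb_k\mid 0\leq j\leq m\},\qquad g_k=-m .
\]
Expand $Z=\sum_Lc_L[L]$ over inequivalent simple objects, with $c_L\neq0$.
By (C2) and Lemma~\ref{lem:maximal}, every $u\in\supp[L]$ satisfies
\[
 g+mb_k\preceq\codeg L\preceq u\preceq\deg L\preceq g.
\]
The columns are linearly independent, so $u\in\Sigma$. Since
$[L]\in\cU_q(\bt)$, Lemma~\ref{lem:Laurent}(3) shows that $[L]$ is a
$\Bbbk$-multiple of $Z$. Hence only one $L$ occurs. Comparing leading
coefficients shows that $Z$ is a simple class.
\end{proof}

\section{Quiver Hecke algebras}\label{sec:KLR}

Let $R$ be a quiver Hecke algebra of type $C$ over a field, with any choice
of its defining polynomials. Let $\bw=(i_1,\ldots,i_r)$ be a reduced word
for $w$, and put $w_k=s_{i_1}\cdots s_{i_k}$. Let $k^{\max}$ be the last
position of color $i_k$. The category $\sC_w$ of \cite{KKOP18} is a monoidal
category of finite-dimensional graded $R$-modules under the convolution
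$\circ$. It contains the determinantial modules
\[
 M_k=M(w_k\varpi_{i_k},\varpi_{i_k}),\qquad
 M_k^\vee=M(w\varpi_{i_k},w_k\varpi_{i_k}).
\]
We use the following facts. None of them requires $R$ to be symmetric.

\begin{enumerate}
\item[(Q1)] The ring $K(\sC_w)$ is the integral form of
$A_q(\mathfrak n(w))$ \cite{KKOP18}. With the appropriate convention for the
shift, this form equals $\oU_q(\bs(\bw))$, and $M_k$ represents $x_k$
\cite{GY}. The root lattice grading is given, up to sign, by $\wt$. In
particular, $\wt b_k=0$ and simple classes are homogeneous.
\item[(Q2)] Every convolution product of the modules $M_k$ is simple. The
module $M_k^\vee$ is simple, and up to a shift there is an epimorphism
$M_k^\vee\circ M_k\to M_{k^{\max}}$. See \cite[Section~4]{KKOP18} and
\cite[Section~3]{KKOP21}.
\item[(Q3)] For exchangeable $k$, the class $[M_k^\vee]_1$ is the interval
variable of $[k^+,k^{\max}]$. These classes are the exchangeable variables
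of a seed mutation equivalent to $\bs(\bw)$, and $[M_k^\vee]_1$ is pointed at
$e_{k^{\max}}-e_k$ in $\bs(\bw)$. See \cite{GY} and
\cite[Lemma~8.4 and Proposition~8.7]{Qin24}.
\item[(Q4)] There is an exact monoidal functor from $\sC_w$ to a
\emph{rigid} graded monoidal category $\tC_w$ in which the frozen modules
are invertible. Inequivalent simple modules remain simple and inequivalent.
Every simple object of $\tC_w$ is the product of a simple module and powers
of frozen modules, and $K(\tC_w)$ is the localization of $K(\sC_w)$ at the
frozen classes. See \cite{KKOP21,KKOP23}.
\end{enumerate}

\begin{theorem}\label{thm:KLR}
The category $\tC_w$ is a pointed categorification of $\cU_q(\bs(\bw))$, and
$\sC_w$ is a pointed categorification of
$\oU_q(\bs(\bw))=\oA_q(\bs(\bw))$.
\end{theorem}

\begin{proof}
We check the hypotheses of Theorem~\ref{thm:criterion} for $\tC_w$. The two
Grothendieck rings are identified by (Q1), (Q4), and \eqref{eq:wordAU}. The
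localized monomials of $\bs(\bw)$ are simple classes by (Q2) and (Q4).

By (Q2), there is a nonzero morphism
$M_{k^{\max}}^{-1}\circ M_k^\vee\circ M_k\to\mathbf 1$, up to a shift. By
adjunction it gives a nonzero morphism from
$M_{k^{\max}}^{-1}\circ M_k^\vee$ to a dual of $M_k$, the same dual for all
$k$. Both objects are simple, so they are isomorphic. The automorphism
$\theta$ induced by this duality therefore satisfies
\[
 \theta(x_k)=x_{k^{\max}}^{-1}\,[M_k^\vee]_1 .
\]
It inverts the frozen variables, because the dual of an invertible object is
its inverse. By (Q3), $\theta$ is a twist at $\bs(\bw)$. This proves the
first assertion.

The simple classes of $\sC_w$ form a subset of those of $\tC_w$, and they
span $\oU_q(\bs(\bw))$. This gives (C1) and (C2) for $\sC_w$. The functor in
(Q4) is exact and preserves simple objects, so it preserves semisimple
quotients and subobjects. Hence (C3) also descends to $\sC_w$.
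\end{proof}

\section{Categorification of braid varieties}\label{sec:braid}

\subsection{Arbitrary words}

\begin{proposition}\label{prop:word}
For every word $\beta$, and over every field, $\oU_q(\bs(\beta))$ has a
pointed categorification.
\end{proposition}

\begin{proof}
Adjoin new indices $\infty_1,\ldots,\infty_r$ to $I$, with
\[
 (\alpha_{\infty_a},\alpha_{\infty_b})=2\delta_{ab},\qquad
 (\alpha_{\infty_a},\alpha_i)=-2d_i\quad(i\in I).
\]
This is a symmetrizable Cartan datum. Consider the word
$\bw=(\infty_1,i_1,\ldots,\infty_r,i_r)$. Any two consecutive letters
generate an infinite dihedral group, so no braid move applies to it. By Tits'
theorem, $\bw$ is a reduced word for an element $w$. We mark the data of
$\bs(\bw)$ with tildes and put $\gamma_p=\alpha_p^{\bw}$. All odd vertices
are frozen.

\smallskip\noindent\emph{The lattice.}
Let $\epsilon_a(\gamma)$ be the coefficient of $\alpha_{\infty_a}$ in
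$\gamma$, and put
\[
 L=\{g\in\ZZ^{2r}\mid\epsilon_a(\wt g)=0\text{ for all }a\}.
\]
We have $e_{2b-1}=\tilde u_{2b-1}$, and the matrix
$(\epsilon_a(\gamma_{2b-1}))_{a,b}$ is unitriangular. So forgetting the odd
coordinates is an isomorphism $L\to\ZZ^r$. Let $\iota$ be its inverse. The
column $\tilde b_{2k}$ has weight zero, and it projects to $b_k$ by
\eqref{eq:B}. Hence $\iota(b_k)=\tilde b_{2k}$.

Delete the reflections $s_{\infty_k},\ldots,s_{\infty_1}$, in this order,
from the expression for $\gamma_{2k}$. Deleting $s_{\infty_a}$ changes the
value by an integer multiple of $\gamma_{2a-1}$, and the final value is
$\alpha_k^\beta$. Therefore
\begin{equation}\label{eq:iota}
 \iota(u_k)\in\tilde u_{2k}+\sum_{a\leq k}\ZZ\tilde u_{2a-1},\qquad
 \wt\iota(u_k)=\alpha_k^\beta .
\end{equation}

\smallskip\noindent\emph{The form.}
We claim that, for all $p$ and $a$,
\begin{equation}\label{eq:frozenform}
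 \widetilde\Lambda(\tilde u_p,\tilde u_{2a-1})
 =2\epsilon_a(\gamma_p)-(\gamma_p,\gamma_{2a-1}).
\end{equation}
For $p<2a-1$ we have $\epsilon_a(\gamma_p)=0$, and for $p=2a-1$ both sides
vanish. For $p>2a-1$, write $\gamma_p=w_{2a-2}s_{\infty_a}\mu$ with
$\epsilon_a(\mu)=0$. Then $\epsilon_a(\gamma_p)$ and
$(\gamma_p,\gamma_{2a-1})$ both equal $-(\mu,\alpha_{\infty_a})$. In each
case \eqref{eq:frozenform} follows from \eqref{eq:Lambda}.

Let $k<l$. By \eqref{eq:iota} and \eqref{eq:frozenform}, the identity
$\widetilde\Lambda(\iota u_k,\tilde u_p)=-(\alpha_k^\beta,\gamma_p)$ holds
for every odd $p$. By \eqref{eq:Lambda} it also holds for $p=2l$. Hence
\[
 \widetilde\Lambda(\iota u_k,\iota u_l)
 =-(\alpha_k^\beta,\wt\iota u_l)=\Lambda(u_k,u_l).
\]
Thus $x^g\mapsto\tilde x^{\iota g}$ identifies $\cT_q(\bs(\beta))$ with the
degree-zero part of $\cT_q(\bs(\bw))$ for the grading
$(\epsilon_a\circ\wt)_a$.

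\smallskip\noindent\emph{The category.}
Since $\iota(b_k)=\tilde b_{2k}$, this map sends $x_k'$ to the normalized
product of $\tilde x_{2k}'$ and a Laurent monomial in the odd variables. The
mutated columns again have weight zero and project to the mutated columns of
$\bs(\beta)$. By induction, the same description holds for all pairs of
corresponding seeds. In particular, cluster monomials go to localized
cluster monomials, and the orders $\preceq$ correspond.

It follows that $\oU_q(\bs(\beta))$ is the degree-zero part of the
localization of $\oU_q(\bs(\bw))$ at the odd variables. The same is true
classically. This localization is spanned by the classes of simple modules
of $\sC_w$ multiplied by powers of the odd frozen modules. These are
homogeneous simple classes of $\tC_w$, so those of degree zero span
$\oU_q(\bs(\beta))$. The category $\tC_w[\oU_q(\bs(\beta))]$ inherits
(C1)--(C3) from Theorem~\ref{thm:KLR}.
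\end{proof}

\subsection{Subseeds}

\begin{proposition}\label{prop:subseed}
Let $\sC$ be a pointed categorification of $\oU_q(\bt)$, and let $\bt'$ be a
subseed of $\bt$. Then $\oU_q(\bt')$ is spanned by simple classes, and
$\sC[\oU_q(\bt')]$ is a pointed categorification of it.
\end{proposition}

\begin{proof}
Let $\mathbf B$ be the set of simple objects whose classes are supported on
one coset of $\Gamma$ in $\ZZ^J$. Their classes lie in $\oU_q(\bt')$ by
Lemma~\ref{lem:subseed}(2).

Conversely, let $f\in\oU_q(\bt')$ be supported on a coset
$g+\Gamma\subseteq\ZZ^J$. Such elements span $\oU_q(\bt')$ and lie in
$K(\sC)$, by Lemma~\ref{lem:subseed}(1). Let $L$ occur in the expansion of
$f$ in simple classes. Lemma~\ref{lem:maximal} gives $h,h'\in\supp f$ with
$h'\preceq u\preceq h$ for all $u\in\supp[L]$. Write
\[
 u=h+\sum_kn_kb_k,\qquad h'=u+\sum_kn_k'b_k,\qquad n_k,n_k'\geq0 .
\]
Since $h'-h\in\Gamma$ and the columns are independent, $n_k+n_k'=0$ for
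$k\notin J_\ex$. Hence $u\in g+\Gamma$, and $L\in\mathbf B$.

So $\mathbf B$ spans $\oU_q(\bt')$. Supports of simple classes are unchanged
by specialization, and the same argument shows that $\mathbf B$ gives a basis
of $\oU(\bt')$. On a coset of $\Gamma$, the orders of $\bt$ and $\bt'$ agree.
Thus (C1)--(C3) pass to the seed $\bt'$. Applying this after mutations at
$J_\ex$ gives them in every seed.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $\bt$ be any subseed of a seed mutation equivalent to a word seed of
symmetrizable type. Over any field, $\oU_q(\bt)$ has a pointed
categorification $\sD(\bt)$. In particular, Theorem~\ref{intro:main} holds.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:subseed} to the category of
Proposition~\ref{prop:word}. By Section~\ref{sec:subseeds}, this covers the
seeds of braid varieties and of twisted products. Parts (1) and (3) of
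Theorem~\ref{intro:main} are contained in Definition~\ref{def:pointed}.
Parts (2) and (4) follow from Lemma~\ref{lem:consequences} and the
identifications recalled in Section~\ref{sec:subseeds}.
\end{proof}

\subsection{Hernandez--Leclerc categories}
In this subsection $C$ has type $ADE$ and $\bt=\bs(\delta(\beta),\beta)$. We
recall the setting of \cite{KKOP25,Bi3}.

The bosonic extension algebra $\hA$ is a domain. Multiplication gives a
linear isomorphism $\hA_{\geq1}\otimes\hA_{\leq0}\cong\hA$. The integral
form of $\hA$ contains the subalgebra $\hA_\Bbbk(\beta)=\oA_q(\bs(\beta))$.
This subalgebra and the integral form of $\hA_{\geq1}$ are each spanned by a
subset of the global basis. For a complete duality datum $\DD$ of type $C$
over a quantum affine algebra, Bi defines
\[
 \mathbf A(\beta)=\hA_\Bbbk(\beta)\cap\hA_{\geq1},\qquad
 \sD_\DD(\beta)=\sC_\DD(\beta)\cap\sC_\DD[1,\infty).
\]
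By \cite[Theorem~1.3]{Bi3}, the cluster variables of $\bt$ lie in
$\mathbf A(\beta)$, and inverting the frozen ones gives $\cU_q(\bt)$. For
the $Q$-data considered there, $\mathbf A(\beta)$ is the quantum
Grothendieck ring of $\sD_\DD(\beta)$.

\begin{theorem}\label{thm:HL}
One has $\mathbf A(\beta)=\oU_q(\bt)$. For every quantum affine algebra,
twisted or untwisted, and every complete duality datum $\DD$ of type $C$, one
has $K_0(\sD_\DD(\beta))\cong\oU(\bt)$. Under this isomorphism, cluster
monomials are classes of real simple modules.
\end{theorem}

\begin{proof}
By \eqref{eq:wordAU}, $\hA_\Bbbk(\beta)=\oU_q(\bs(\beta))$. Since
$\mathbf A(\beta)\subseteq\cU_q(\bt)$ and $\bt$ is saturated,
Lemma~\ref{lem:subseed}(3) gives $\mathbf A(\beta)\subseteq\oU_q(\bt)$.

Conversely, let $f\in\oU_q(\bt)$. Then $f\in\hA_\Bbbk(\beta)$ by
Lemma~\ref{lem:subseed}(1). Also $x^af\in\hA_{\geq1}$ for some frozen
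monomial $x^a\in\hA_{\geq1}$. The algebra $\hA$ is a free left module over
the domain $\hA_{\geq1}$, with a basis containing $1$. Hence
$f\in\hA_{\geq1}$, and the first assertion follows.

For arbitrary $\DD$, \cite{KKOP25} identifies the specialization of the
integral form of $\hA$ at $q^{1/2}=1$ with the Grothendieck ring of the
Hernandez--Leclerc category. The specializations of $\hA_\Bbbk(\beta)$ and
of the integral form of $\hA_{\geq1}$ become $K_0(\sC_\DD(\beta))$ and
$K_0(\sC_\DD[1,\infty))$. The cluster monomials of $\bs(\beta)$ become
classes of real simple modules.

The intersection of these two Grothendieck rings is $K_0(\sD_\DD(\beta))$,
since both are spanned by classes of simple modules. It is also the
specialization of $\mathbf A(\beta)$, since both are spanned by specialized
global basis elements. By Theorem~\ref{thm:main}, that specialization is
$\oU(\bt)$. Finally, cluster monomials of $\bt$ are cluster monomials of
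$\bs(\beta)$.
\end{proof}

\subsection{Open Richardson varieties}
Let $R$ be symmetric, and let $\bw$ be a reduced word for $w\geq v$. In
\cite{KKOP26}, the inclusions \eqref{eq:sandwich} are proved for a subseed
of a seed of $\sC_w$ in the mutation class of $\bs(\bw)$. As explained in
the introduction of that paper, this subseed is $\bs(v,\bw)$; see also
\cite{Bi2}.

\begin{theorem}\label{thm:Cwv}
One has $K(\sC_{w,v})=\oU_q(\bs(v,\bw))$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:KLR} and Proposition~\ref{prop:subseed}, the right side
is spanned by classes of simple modules $L\in\sC_w$. Given such an $L$,
choose $M$ representing a monomial of $\bs(v,\bw)$ such that $[M\circ L]$ is
a polynomial in the variables of that seed. Then $M\circ L\in\sC_{w,v}$, by
the first inclusion in \eqref{eq:sandwich}.

By definition \cite{KKOP18}, a module lies in $\sC_{w,v}$ when the weights
of the initial segments and of the final segments of the words in its
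character lie in two prescribed cones. By the shuffle formula, every such
weight for $L$ is also one for $M\circ L$. Thus $L\in\sC_{w,v}$. The reverse
inclusion is part of \eqref{eq:sandwich}.
\end{proof}

\section{An example in type \texorpdfstring{$D_4$}{D4}}\label{sec:example}

Label the central node of $D_4$ by $0$ and the other nodes by $1,2,3$. Put
\[
 \bw=(0,1,2,3,0,1,2,3,0),\qquad v=s_1s_2s_3,\qquad\beta=\bw\bw .
\]
The word $(0,1,2,3)^3$ is a reduced word for $w_0$. Hence $\bw$ is reduced
and $\delta(\beta)=w_0$. The mechanism below is the loop element of a
Kronecker seed, familiar from the annulus. That the equality of cluster and
upper cluster algebras can depend on inverting frozen variables was observed
in \cite{BMS}.

\begin{theorem}\label{thm:example}
The seeds $\bs(v,\bw)$ and $\bs(w_0,\beta)$ have the same exchange matrix.
For each of them, $\oA\neq\oU$ and $\oA_q\neq\oU_q$.
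\end{theorem}

\begin{proof}
\emph{The seeds.}
By \eqref{eq:B}, the columns of $\bs(\bw)$ are
\begin{gather*}
 b_1=e_2+e_3+e_4-e_5,\qquad b_k=e_5-e_1-e_{k+4}\quad(k=2,3,4),\\
 b_5=e_1+e_6+e_7+e_8-e_2-e_3-e_4-e_9 .
\end{gather*}
The leftmost subexpression for $v$ uses the positions $2,3,4$. The algorithm
mutates once at each of them and marks $6,7,8$. The new columns are
\begin{gather*}
 b_1'=2e_5-e_2-e_3-e_4,\qquad b_k'=e_1+e_{k+4}-e_5\quad(k=2,3,4),\\
 b_5'=e_2+e_3+e_4-2e_1-e_9 .
\end{gather*}
So $\bs(v,\bw)$ has exchangeable vertices $1,5$ and frozen vertices
$2,3,4,9$.

The leftmost subexpression for $w_0$ in $\beta$ uses the positions
$1,\ldots,9,11,12,13$. When the first letter of a word is used, the
corresponding step is the standard mutation sequence through interval
variables. It leaves the word seed of the remaining letters as the saturated
subseed on the unmarked vertices; see \cite[Section~8]{Qin24} and \cite{SW}.
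Thus the first nine steps leave the exchange matrix of $\bs(\bw)$. The last
three steps are the three mutations above. This proves the first assertion.

\smallskip\noindent\emph{An element of $\oU$.}
Put $x=x_1$, $y=x_5$, $f=x_9$, and $h=x_2'x_3'x_4'$. The exchange relations
are
\[
 xx'=y^2+h,\qquad yy'=fx^2+h .
\]
Consider
\[
 z=\frac{y^2+fx^2+h}{xy}.
\]
Its part with $x$-exponent $-1$ is $x'/y$, and its part with $y$-exponent
$-1$ is $y'/x$. By Lemma~\ref{lem:Laurent}, $z\in\oU$.

\smallskip\noindent\emph{A grading.}
Give $x$ and $y$ degree $3$, give $x_2',x_3',x_4'$ degree $2$, and give $f$
degree $0$. Erase the row of $f$ from the exchange matrix. In the columns
$1$ and $5$, the remaining rows are $(0,-2)$, $(2,0)$, and three copies of
$(-1,1)$. Mutation in either direction negates this matrix. Hence every
exchange relation in the mutation class has the form
\[
 uu'=f^a\,\tilde u^{\,2}+f^{a'}h,
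\]
where $u$ and $\tilde u$ are the exchangeable variables of a seed. By
induction, all exchangeable cluster variables are homogeneous of degree $3$.
The degree-zero part of $\oA$ is therefore $\ZZ[f]$. The element $z$ has
degree $0$ and is not in $\ZZ[f]$, so $z\notin\oA$.

Finally, specialization maps $\oA_q$ onto $\oA$, and it maps $\oU_q$ onto
$\oU$ by Theorem~\ref{thm:main}. Hence $\oA_q\neq\oU_q$.
\end{proof}

By Theorems~\ref{thm:HL} and~\ref{thm:Cwv}, the cluster variables in this
example generate a proper subring of the Grothendieck ring of
$\sD_\DD(\beta)$, and of $K(\sC_{w,v})$. So the algebra $\oU_q$ in
Theorem~\ref{intro:main} cannot be replaced by $\oA_q$, even in simply-laced
finite type.

\end{document}
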